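\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem*{thm}{\textsc{Main Theorem}}
\newtheorem*{coro}{Corollary}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defin}[teo]{Definition}

\begin{document}
\title[Non-persistence of complex limit cycles]{The non-persistence of complex limit cycles of polynomial foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the space of all polynomial vector fields of a given large degree in $\C^2$. We prove that there is a hyperbolic complex limit cycle which cannot be continued along any path of a $C^2$-open set of paths in this space. This set contains straight segments. The cycle remains hyperbolic, and inside a fixed ball, until it disappears. This answers in the negative the persistence problem of Petrovskii--Landis and Ilyashenko.
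\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $\A_n$ be the vector space of polynomial vector fields of degree at most $n$ on $\C^2$. Outside its zeros, $X\in\A_n$ defines a foliation by Riemann surfaces. We call \textbf{cycle} of $X$ a free homotopy class of loops in a leaf, and \textbf{multiplier} of the cycle the derivative $\mu\in\C^*$ of its holonomy. When $|\mu|\neq1$ the cycle is a \textbf{hyperbolic limit cycle}, and it survives every small deformation of $X$. Let $(X_t)_{t\in[0,1]}$ be a path in $\A_n$. A \textbf{continuation} of a cycle $\gamma_0$ of $X_0$ on an interval $I\ni0$ is a family of cycles $\gamma_t$ of $X_t$, $t\in I$, which is represented, locally in $t$, by a continuous family of loops. The $\gamma_t$ are not required to be limit cycles. We say that $\gamma_0$ \textbf{persists} along the path if it has a continuation on $[0,1]$.

The fibres of a polynomial form a fibration outside finitely many values, so their cycles can be carried along any path which avoids these values. Near a non-dicritical singular point of general type, part of this picture remains without a first integral. By the incompressibility theorem of Mar\'{\i}n and Mattei \cite{MM}, in a suitable neighbourhood of the separatrices the fundamental group of each leaf embeds in that of the complement of the separatrices. The loops of all the leaves are thus recorded in one fixed group.

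Whether the cycles of polynomial vector fields can be kept under control globally is the \textbf{persistence problem}. It asks whether a limit cycle persists along a generic path of $\A_n$, for instance along all paths which avoid an exceptional set of real codimension two. A statement of this kind is a key step in the attempt of Petrovskii and Landis \cite{PL} on Hilbert's 16th problem, where cycles are carried from an arbitrary equation to a nearly integrable one. Ilyashenko put it forward as an open problem \cite{I1,I2}. He proved persistence under a hypothesis of simultaneous uniformization of the leaves \cite{I2}. He also proved it for cycles which stay near a hyperbolic polycycle with fixed characteristic numbers \cite{I3}. We show that in general it fails, and that the failure is stable.

\begin{thm}
There is an integer $n_0$ with the following property. For each $n\geq n_0$ there exist a straight segment $(X^*_t)_{t\in[0,1]}$ in $\A_n$, a hyperbolic limit cycle $\gamma^*$ of $X^*_0$, a ball $\mathbb B\subset\C^2$ and a neighbourhood $\V$ of the segment in $C^2([0,1],\A_n)$ such that, for every path $(X_t)\in\V$, the cycle $\gamma_0$ of $X_0$ close to $\gamma^*$ has a continuation $(\gamma_t)$ on an interval $[0,t_*)$, $0<t_*<1$, and:
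\begin{enumerate}
\item each $\gamma_t$ is a hyperbolic limit cycle, represented by a loop in $\mathbb B$;
\item the multiplier of $\gamma_t$ tends to $0$ as $t\to t_*$;
\item $\gamma_0$ has no continuation on $[0,t_*]$.
\end{enumerate}
In particular $\gamma_0$ persists along no path of $\V$.
\end{thm}

The segments close to $(X_t^*)$ belong to $\V$, and the radial projection from a point is locally Lipschitz away from that point. Hence no exceptional set can restore persistence, even one that depends on the cycle.

\begin{coro}
For $n\geq n_0$, every $X$ in a non-empty open subset of $\A_n$ has a hyperbolic limit cycle which does not persist along $[X,X']$, for all $X'$ in a non-empty open set. If $\mathcal E\subset\A_n$ has zero Hausdorff measure in dimension $\dim_\R\A_n-1$, almost all these segments avoid $\mathcal E\setminus\{X\}$.
\end{coro}

The same holds for foliations of degree $n$ of $\mathbb P^2$. Indeed they are defined by a linear space lying between $\A_n$ and $\A_{n+1}$, and our criterion (\ref{criterion}) applies unchanged to loops in $\mathbb P^2$.

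The closest earlier results concern holonomy maps. Calsamiglia, Deroin, Frankel and Guillot \cite{CDFG} disproved a conjecture of Loray by constructing holonomy germs between algebraic curves with large singular sets: natural boundaries for some Riccati foliations, and Cantor sets or open sets for generic foliations. There the foliation is fixed and the curves are part of the data. Moreover a large singular set need not obstruct a generic path, as Hussenot showed for Brownian paths and a class of Riccati foliations \cite{H}. As for cycles, Dimitrov \cite{D} found families which leave a large domain of $\C^2$, which does not exclude their continuation outside it.

Two questions are left open. The integer $n_0$ comes from approximation theorems and is not computed, so we say nothing about quadratic fields. We also do not exclude that our cycle persists along some path which is only $C^0$-close to the segment.

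Our cycle crosses a Reeb annulus: it spirals out of one closed orbit and into another. As the parameter varies, its entry point moves towards the first orbit, and the cycle has to make more and more turns on both sides. By itself this process is unstable, since a lateral error is magnified at each turn. We therefore place a saddle on the way. Each new turn passes the saddle on one side or the other, and the two determinations of the Dulac map correct the error in opposite directions.

The paper is organized as follows. Chapter \ref{s1} gives a criterion of non-persistence. In Chapter \ref{s2} we introduce trapped curves, which express the stability just described. In Chapter \ref{s3} we reduce the main theorem to an existence theorem for a block (\ref{existence}) and to a closing proposition (\ref{closing}). These are proved in the last two chapters.

\section{Continuation of cycles}\label{s1}

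\subsection{Holonomy maps with parameters}
For a bounded open set $\OO\subset\C^2$, let $\B(\OO)$ be the Banach space of bounded holomorphic vector fields on $\OO$. Consider a path in a leaf of $X_0\in\B(\OO)$, with its ends on two transversals. For $X$ near $X_0$ it lifts to the leaves of $X$, starting from any nearby point of the first transversal. The end of the lift depends holomorphically on $X$ and on the starting point. Homotopies lift in the same way.

By a \textbf{holonomy map} we mean a holomorphic function given in this way by a continuous family of paths. Composition corresponds to concatenation. We write $f\simeq f'$ when the paths defining $f$ and $f'$ are homotopic in the leaves, with fixed ends. A fixed point of a holonomy map defines a cycle, whose multiplier is the derivative at that point. Nothing changes if $X$ is multiplied by a function without zeros.

\subsection{A criterion of non-persistence}
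A cycle $\gamma$ of $X\in\A_n$ with multiplier $\neq1$ corresponds to a simple fixed point. So each field near $X$ has a unique cycle near $\gamma$. Its multiplier defines a germ $m_\gamma$ of holomorphic function on $(\A_n,X)$, which depends only on the class $\gamma$.

\begin{lema}\label{criterion}
Let $(X_t)_{t\in[0,t_*]}$ be a continuous path, and $(\gamma_t)$ a continuation on $[0,t_*)$ whose multipliers satisfy $\mu_t\neq1$ and $\mu_t\to0$ as $t\to t_*$. Then $\gamma_0$ has no continuation on $[0,t_*]$.
\end{lema}

\begin{proof}
Let $(\gamma'_t)$ be such a continuation. Its multipliers $\mu'_t$ are continuous and non-zero on $[0,t_*]$. Consider the set of $t<t_*$ such that $\mu'_t\neq1$ and $m_{\gamma'_t}=m_{\gamma_t}$. It contains $0$, and it is open by uniqueness of the nearby cycle.

Let $t<t_*$ be in its closure. Then $\mu'_t=\mu_t\neq1$, so $m_{\gamma_t}$ and $m_{\gamma'_t}$ are both defined on a ball around $X_t$. They agree near some point of this ball, hence everywhere on it. The set is therefore all of $[0,t_*)$, and $\mu'_{t_*}=0$, which is absurd.
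\end{proof}

\section{Trapped curves}\label{s2}

\subsection{Definitions}
Throughout the paper we put
\[
\lambda=1.1,\qquad \rho=\sqrt\lambda,\qquad J=[-1,\,0.96],\qquad N=\{\Re h<0.98,\ |h|<3/2\}.
\]
Note that $1.04<\rho<1.05$ and $0.95<1/\rho<0.96$. The $C^k$ norm of a function is the maximum of the sup norms of its derivatives of order at most $k$.

\begin{defin}
Two families $f^\eps_s$, $s=\pm1$, of holomorphic maps on $N$, holomorphic in $\eps$, form a \textbf{recentring pair} if, uniformly on $N$,
\[
f^\eps_s(h)=\lambda h+\eps\big(A(h)+isK(h)\big)+O(\eps^2),
\]
where $A$ and $K$ are bounded, holomorphic, real on the real axis, and
\[
\|K(r)-(\lambda r-2)\|_{C^2(J)}\leq10^{-6}.
\]
\end{defin}

\begin{defin}
Let $\eps>0$. A $C^2$ map $\sigma:I\to\C$, with $I\subset[0,1]$ an interval, is a \textbf{trapped curve} if $\Re\sigma$ is a decreasing diffeomorphism onto $[-1,\rho]$, and if its inverse $\tau$ and the function $\eta=\eps^{-1}\Im\sigma\circ\tau$ satisfy
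\[
|\tau'|,\,|\tau''|\leq1,\qquad|\eta(1)|\leq2,\qquad|\eta(1)+\eta'(1)|\leq5,\qquad|\eta''|\leq10^{-2}.
\]
A sign $s$ is \textbf{admissible} for $\sigma$ if $s\,\eta(1)\geq-10^{-2}$.
\end{defin}

These inequalities give $\|\eta\|_{C^2}\leq20$. So a trapped curve satisfies
\begin{equation}\label{speed}
\Im\sigma=O(\eps),\qquad|\sigma'|\geq1,\qquad\arg(-\sigma')=O(\eps).
\end{equation}

\subsection{Invariance and existence of trapped curves}
Fix a recentring pair. The recurrence in the next proof is that of a second-order sigma-delta modulator with one unstable pole, a device known in signal processing \cite{S}. We need only one explicit invariant region.

\begin{prop}\label{trap}
For $\eps>0$ small enough the following holds. Let $\sigma$ be a trapped curve and $s$ an admissible sign. Let $f(t,h)$ be within $\eps^2$ of $f^\eps_s(h)$ in the $C^2$ norm on $[0,1]\times N$. Then $t\mapsto f(t,\sigma(t))$ is a trapped curve on a subinterval $\tilde I\subset I$. On $\tilde I$ we have $\Re\sigma\in J$, and at the left end of $\tilde I$ we have $\Re\sigma=1/\rho+O(\eps)$.
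\end{prop}

\begin{proof}
Since $\tau$ and $\eta$ are bounded in $C^2$, we have in $C^2(J)$, uniformly in $\sigma$,
\[
f\big(\tau(r),\,r+i\eps\eta(r)\big)=\lambda r+\eps A(r)+i\eps\big(\lambda\eta(r)+sK(r)\big)+O(\eps^2).
\]
The real part is a diffeomorphism $\psi(r)=\lambda r+O(\eps)$ whose image contains $[-1,\rho]$. We take $\tilde I=\tau(\psi^{-1}[-1,\rho])$. The functions attached to the new curve are
\[
\tilde\tau=\tau\circ\psi^{-1},\qquad\tilde\eta=(\lambda\eta+sK)\circ\psi^{-1}+O(\eps).
\]
For small $\eps$ this gives $|\tilde\tau'|,|\tilde\tau''|\leq1$ and $|\tilde\eta''|\leq10^{-2}/\lambda+10^{-4}<10^{-2}$. It also shows that $\tilde\eta(r)$ is within $10^{-4}$ of $\lambda\eta(r/\lambda)+s(r-2)$ in the $C^1$ norm.

Put $p=\eta(1)$ and $v=\eta(1)+\eta'(1)$, and define $\tilde p,\tilde v$ likewise. Taylor's formula at $1$ gives, with errors at most $2\cdot10^{-3}$,
\[
\tilde p\approx1.2\,p-0.1\,v-s,\qquad\tilde v\approx0.2\,p+0.9\,v.
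\]
As $-10^{-2}\leq sp\leq2$, we have $|1.2\,p-s|\leq1.4$. Hence $|\tilde p|\leq1.91$ and $|\tilde v|\leq4.91$.
\end{proof}

A map $f$ uniformly close to $\lambda h$ on $N$ has a repelling fixed point $p$ near $0$, with multiplier $\nu$ near $\lambda$. By Koenigs' theorem it has a \textbf{Poincar\'e function} $\Lambda$, holomorphic in parameters, such that
\[
\Lambda(0)=p,\qquad\Lambda'(0)=1,\qquad f(\Lambda(u))=\Lambda(\nu u).
\]
The functional equation extends $\Lambda$ to the disc $|u|<1.07$, where it is close to the identity.

\begin{lema}\label{initial}
Let $\Lambda$ be the Poincar\'e function of $f^\eps_+$, with $\eps>0$ small. There is an affine map $u:[0,1]\to\C$ such that $u(t)$ and $\sigma(t)=\Lambda(u(t))$ both equal $1.06-2.1\,t+O(\eps)$ in $C^2$, and such that the part of $\sigma$ where $-1\leq\Re\sigma\leq\rho$ is trapped, with strict inequalities.
\end{lema}

\begin{proof}
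Write $\Lambda(u)=u+\eps L(u)+O(\eps^2)$. Differentiating twice the terms of order $\eps$ in the functional equation gives
\[
\lambda^2L''(\lambda u)=\lambda L''(u)+(A+iK)''(u).
\]
So for real $|r|\leq1.05$,
\[
|\Im L''(r)|=\Big|\sum_{j\geq1}\lambda^{-j-1}K''(\lambda^{-j}r)\Big|\leq10^{-5}.
\]
Choose $a_0,a_1\in\R$ such that $a_0+a_1r+\Im L(r)$ and its derivative vanish at $r=1$. Put $u=r+i\eps(a_0+a_1r)$ with $r=1.06-2.1\,t$. Then $\eta(r)=a_0+a_1r+\Im L(r)+O(\eps)$ in $C^2$, and the inequalities follow.
\end{proof}

\section{Reduction of the proof of the main theorem}\label{s3}

\subsection{Existence of a block and closing}
In the Riemann surface of the logarithm consider the sector
\[
\Sigma=\{0<|\zeta|<3,\ |\arg\zeta|<3\pi/2\}.
\]
If $F$ is a function of $h=1+\zeta$, $\zeta\in\Sigma$, we denote by $F_s$ its determination on $N$ given by $\pi/2<s\arg\zeta<3\pi/2$.

\begin{teo}[\bf existence of a block]\label{existence}
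There exist a bounded open set $\OO\subset\C^2$, polynomial vector fields $X^\eps=X^0+\eps Z$, a neighbourhood $\U$ of $X^0$ in $\B(\OO)$, two transversals $T,T'$ and a number $0<\delta<0.1$ with the following properties. For $X\in\U$ there are coordinates $h$ on $T$ and $y$ on $T'$, and bounded holonomy maps $F:T\to T$, $b:T\to T'$, $g:T'\to T'$ along paths in $\OO$, all holomorphic in $X$, such that:
\begin{enumerate}[(a)]
\item $F$ is defined for $h=1+\zeta$, $\zeta\in\Sigma$, and tends uniformly to $\lambda h$ as $X\to X^0$;
\item $b$ maps $Q=\{1.02<\Re h<1.2,\ |\Im h|<\delta\}$ into a bounded convex open set $V$, and $g$ maps $V$ into a compact subset of $V$, with $|g'|\leq\lambda^{-4}$;
\item $b\simeq g\circ b\circ F$ on a fixed neighbourhood of $h=\rho$, with $\arg\zeta$ near $0$;
\item the maps $F_\pm$ of the fields $X^\eps$ form a recentring pair;
\item for each small $\eps>0$ there are $C,\beta>0$ such that $|\partial_\zeta F|\leq C|\zeta|^\beta$ for $|\zeta|\leq1$, $|\arg\zeta|\leq5\pi/4$ and all $X$ near $X^\eps$.
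\end{enumerate}
\end{teo}

We denote by $y_X$ the fixed point of $g$. We denote by $p_X$, $\nu_X$ and $\Lambda_X$ the fixed point, its multiplier and the Poincar\'e function of $F_+$.

\begin{prop}[\bf closing]\label{closing}
Let $\U'\subset\U$ be an open neighbourhood of some $X^\eps$. There are polynomial vector fields $X_*$, $Y$, and a polynomial $\Pi$ without zeros on $\overline\OO$, such that $X_*/\Pi\in\U'$ and a leaf of $X_*$ contains a path from $y_{X_*}$ to $p_{X_*}$. The holonomy $k^0_X:T'\to T$ of this path is such that, for $X=X_*+aY$, the function $a\mapsto k^0_X(y_X)-p_X$ has a simple zero at $a=0$.
\end{prop}

Here and below, the maps of the block attached to a polynomial field $X$ near $X_*$ are those of $X/\Pi$.

\subsection{Proof of the main theorem}
Fix $\eps>0$ so small that (\ref{trap}), (\ref{initial}) and (e) apply, and that the terms $O(\eps)$ are negligible compared with $\delta$, with the neighbourhood in (c) and with the numerical margins below. Let $u(t)$ be given by (\ref{initial}). Choose a neighbourhood $\U'$ of $X^\eps$ on which (e) holds, on which $F_\pm$ is within $\eps^2/2$ in $C^2(N)$ of the corresponding map of $X^\eps$, and on which $\Lambda_X\circ u$ satisfies the conclusion of (\ref{initial}). Apply (\ref{closing}) to $\U'$, and let $n_0$ be the larger of the degrees of $X_*$ and $Y$. Let $n\geq n_0$.

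\medskip\noindent\textbf{Step 1: choice of the segment.}
We use the usual rescaling from parameter space to phase space, as in \cite{T}. For $X=X_*+aY$ we have $\Lambda_X^{-1}(k^0_X(y_X))=c_1a+O(a^2)$ with $c_1\neq0$. For a large integer $\ell$ put
\[
k=F_+^{\ell}\circ k^0,\qquad X^*_t=X_*+\frac{u(t)}{c_1\,\nu_{X_*}^{\ell}}\,Y.
\]
When $a=u/(c_1\nu_{X_*}^\ell)$ with $u$ bounded, $(\nu_X/\nu_{X_*})^\ell\to1$ as $\ell\to\infty$. Hence
\[
k_X(y_X)=\Lambda_X\big(\nu_X^\ell(c_1a+O(a^2))\big)\longrightarrow\Lambda_{X_*}(u)
\]
locally uniformly on $|u|<1.07$. Moreover $X^*_t\to X_*$ in $C^2$. We can therefore fix $\ell$, and then a bounded $C^2$-neighbourhood $\V$ of $(X^*_t)$, such that for every $(X_t)\in\V$:
\begin{itemize}
\item the maps $(t,h)\mapsto F_s(X_t,h)$ satisfy the hypothesis of (\ref{trap});
\item the curve $\sigma_0(t)=k_{X_t}(y_{X_t})$ satisfies the conclusion of (\ref{initial});
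\item for $X$ in a ball of fixed radius around $X_t$, we have $X/\Pi\in\U'$, and $k_X$ is defined and uniformly bounded on a disc of fixed radius around $y_X$.
\end{itemize}
From now on we fix a path in $\V$. The constants $c,C>0$ do not depend on this path, nor on the integers $j,m$ and the signs introduced below.

\medskip\noindent\textbf{Step 2: the return maps.}
Suppose that signs $s_1,\dots,s_j$ have been chosen, and put
\[
\Phi_j(X,y)=F_{s_j}\circ\dots\circ F_{s_1}\circ k(y),\qquad\sigma_j(t)=\Phi_j(X_t,y_{X_t}).
\]
Suppose also that each $s_i$ is admissible for $\sigma_{i-1}$. By (\ref{trap}) the curves $\sigma_i$, $i\geq1$, are trapped on nested intervals $I_i$. Let $t_i$ be the left end of $I_i$. We put $I_0=[0,1]$ and $t_0=0$. The estimates (\ref{speed}) hold for $\sigma_0$ on all of $I_0$.

Let $t\in I_j$. The points $\sigma_i(t)$, $i<j$, are within $O(\eps)$ of $J$, hence at distance at least $10^{-2}$ from $\partial N$. By (a) we have $|F_\pm'|\leq\lambda^2$ on $N$. So if we move $X$ and $y$, the displacement $d_i$ of the $i$-th point satisfies $d_{i+1}\leq\lambda^2d_i+C\|X-X_t\|$. It follows that $\Phi_j$ is defined, and $|\partial_y\Phi_j|\leq C\lambda^{2j}$, for
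\begin{equation}\label{ball}
\|X-X_t\|\leq c\lambda^{-2j},\qquad|y-y_X|\leq c\lambda^{-2j}.
\end{equation}

Consider the region
\[
\Sigma_0=\{\zeta\in\Sigma:\ |\Re\zeta|<0.065,\ |\Im\zeta|<\delta/2,\ |\arg\zeta|<5\pi/4\}.
\]
By (a), $F$ maps it into a compact subset of $Q$. Let $m$ be a large integer. By (b), $g^{m+j}$ maps $V$ within $C\lambda^{-4(m+j)}$ of $y_X$. Hence the holonomy map
\[
\Phi_j\circ g^{m+j}\circ b\circ F:T\longrightarrow T
\]
is defined for $\zeta\in\Sigma_0$ and $X$ as in (\ref{ball}). Write it as $\Phi_j(X,y_X)+E_j(X,\zeta)$. The bound on $\partial_y\Phi_j$, Cauchy's inequality on the ball (\ref{ball}), and (e) give respectively, at $X=X_t$,
\begin{equation}\label{error}
|E_j|\leq C\lambda^{-4m-2j},\quad\|\partial_XE_j\|\leq C\lambda^{-4m},\quad|\partial_\zeta E_j|\leq C\lambda^{-4m-2j}|\zeta|^\beta.
\end{equation}
The fixed points of this holonomy map, for the field $X_t$, are the solutions of
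\begin{equation}\label{fixed}
\zeta=\sigma_j(t)-1+E_j(X_t,\zeta).
\end{equation}
Each solution gives a cycle of $X_t$ with multiplier $\partial_\zeta E_j$. We fix $m$ so large that the bounds (\ref{error}) are much smaller than $\eps$. These cycles are then hyperbolic. Their loops lie in $\OO$ and in a neighbourhood of the path of (\ref{closing}), hence in a fixed ball $\mathbb B$.

For $j=0$ and $t=0$, the right side of (\ref{fixed}) is a contraction of a small disc around $\sigma_0(0)-1\approx0.06$. Its fixed point defines $\gamma_0$, which depends holomorphically on $X_0$. For the segment itself this is $\gamma^*$.

\medskip\noindent\textbf{Step 3: one stage of the continuation.}
Suppose that $\gamma_0$ has been continued on $[0,t_j]$, and that $\gamma_{t_j}$ is given by a solution of (\ref{fixed}) with $\arg\zeta$ near $0$. We continue this solution by the implicit function theorem. It satisfies
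\[
\zeta'=\frac{\sigma_j'+\partial_XE_j\cdot X_t'}{1-\partial_\zeta E_j}.
\]
By (\ref{speed}) and (\ref{error}), $\zeta'$ is bounded on the current stage and $|\arg(-\zeta')|\leq\pi/8$. So $\Re\zeta$ decreases strictly, while $\zeta$ stays within $|E_j|$ of $\sigma_j-1$. There are two cases.

\emph{First case: $\zeta(t)\to0$ as $t$ increases to some $t_*$.} We stop here. By (\ref{error}) the multiplier tends to $0$.

\emph{Second case: $\zeta$ reaches a point with $\arg\zeta=s\pi/2$, where $s=\pm1$.} At that time $\Re\sigma_j$ is within $|E_j|$ of $1$, and $s\Im\sigma_j\geq-|E_j|$. As $|E_j|$ is much smaller than $\eps$, the sign $s$ is admissible for $\sigma_j$. We put $s_{j+1}=s$. This defines $\sigma_{j+1}$ and a later time $t_{j+1}$, at which $\Re\sigma_j=1/\rho+O(\eps)$.

Until $t_{j+1}$ the direction of $\zeta'$ keeps $\zeta$ away from $0$, in the sector $\pi/2\leq s\arg\zeta\leq9\pi/8$. So $\zeta$ remains in a compact part of $\Sigma_0$, and the solution exists up to $t_{j+1}$. At that time $1+\zeta\in N$ and $F=F_s$. Put $1+\tilde\zeta=F_s(1+\zeta)$. This point is within $\lambda^2|E_j|$ of $\sigma_{j+1}(t_{j+1})=\rho+O(\eps)$. We give $\tilde\zeta$ its argument near $0$. By (c),
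\begin{align*}
\Phi_{j+1}\circ g^{m+j+1}\circ b\circ F(1+\tilde\zeta)
&=F_s\circ\Phi_j\circ g^{m+j}\circ b(1+\tilde\zeta)\\
&=F_s(1+\zeta)=1+\tilde\zeta.
\end{align*}
Thus $\tilde\zeta$ solves (\ref{fixed}) at the index $j+1$. The new loop is obtained from the old one by a change of base point and by the homotopy (c). So it represents the same cycle, and this homotopy lifts to nearby values of $t$. The hypothesis of the present step now holds for $j+1$.

\medskip\noindent\textbf{Step 4: conclusion.}
If the first case never occurs, the times $t_j$ increase strictly to a limit $t_*$, and the cycle is continued on $[0,t_*)$. On $[t_j,t_{j+1}]$ its multiplier is at most $C\lambda^{-2j}$ in modulus, so it tends to $0$ as $t\to t_*$.

In both situations $\Re\sigma_0(t_*)\geq-1$, so $t_*<1$. This proves (1) and (2). Assertion (3) follows from (\ref{criterion}).\qed

\section{Construction of the block}\label{s4}

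In this chapter we prove Theorem (\ref{existence}).

\subsection{The integrable model}
Let $(x,w)$ be coordinates on $\C^2$, and write $x=e^{i\theta}$. Put $\kappa=(\log\lambda)/2\pi$. For a small $d\geq0$ consider
\[
z=w^2+\cos\theta-1+d,\qquad\omega^0=\Big(1-\frac{6z}5\Big)dz+\kappa\,z(1-z)\,d\theta.
\]
The form $\omega^0$ is rational in $(x,w)$, with poles only on $x=0$. It has the multivalued first integral
\[
\widehat H=\varphi(z)\,e^{\kappa\theta},\qquad\varphi(z)=z(1-z)^{1/5}.
\]
The function $\varphi$ increases on $(-\infty,5/6]$ and decreases on $[5/6,1]$. So in the real variables $(\theta,z)$ the annulus $0\leq z\leq1$ is a Reeb component. Taking for $z$ the energy of a pendulum adds a saddle near its boundary $z=0$.

\medskip\noindent\textbf{Step 1: a chart at the saddle.}
On the bidisc $\Delta=\{|\sin\theta|<1/2,\ |w|<1/2\}$ around $(\theta,w)=(0,0)$ we have $|z|<1/2$. The function $\widehat H$ is holomorphic there, with real Taylor coefficients in $(\sin\theta,w)$.

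On $[-\pi,\pi]$ the function $\widehat H(\theta,0)$ has a unique maximum. It is non-degenerate and attained near $0$. Its value $c_0$ is positive for $d>0$ and tends to $0$ with $d$. Near the origin write
\[
\widehat H(\theta,0)=c_0-\Xi(\theta)^2,\qquad\widehat H(\theta,w)-\widehat H(\theta,0)=W^2,
\]
where $\Xi$ is real and increasing, and $W/w$ is a function of $(\theta,w^2)$ which is positive for real values of these variables. The functions $W+\Xi$ and $W-\Xi$ form a chart onto a bidisc of radius $2r_0$. We may take $r_0$ independent of $d$, and the domain of the chart relatively compact in $\Delta$.

For $d=0$, the curve $z=0$, $w>0$ consists of two real arcs. One goes from $(\pi,\sqrt2)$ to the saddle along $W=\Xi$. The other goes from the saddle to $(-\pi,\sqrt2)$ along $W=-\Xi$. Let $T$ be a small disc of the line $x=-1$ around $w=\sqrt2$. The two arcs give holonomy maps from $T$ to $\{W+\Xi=r_0\}$ and from $\{W-\Xi=r_0\}$ to $T$. For all small $d$ these are defined on a fixed disc $|\widehat H|<r_1$.

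We now fix $d>0$ so small that $R=r_0/\sqrt{c_0}\geq10$ and $10c_0<r_1$, and that $\widehat H(\theta,0)<-3c_0$ for the $\theta\in[-\pi,\pi]$ outside the chart. Put
\[
H=\widehat H/c_0,\qquad u_1=(W+\Xi)/\sqrt{c_0},\qquad u_2=(W-\Xi)/\sqrt{c_0}.
\]
Then $H=1+u_1u_2$ on the bidisc $|u_1|,|u_2|<2R$. On $T$ we use the coordinate $h=H$, computed with $\theta=\pi$. A point of $T$ at which $H$, computed with $\theta=-\pi$, has the value $h$ has coordinate $\lambda h$.

\medskip\noindent\textbf{Step 2: the map $F$.}
Let $h=1+\zeta$ with $\zeta\in\Sigma$. We go from $T$ to the point $(u_1,u_2)=(R,\zeta/R)$. We then follow the curve $u_1u_2=\zeta$ to $(\zeta/R,R)$, letting $\log u_2$ run along the segment from $\log(\zeta/R)$ to $\log R$. Finally we go back to $T$. The resulting holonomy is $F(h)=\lambda h$.

For real $h\in[-2,2]$, $h\neq1$, this path has a simple representative. Let $\theta$ decrease from $\pi$ to $-\pi$, and let $z$ be the small real solution of $\varphi(z)=c_0he^{-\kappa\theta}$. Then $w^2$ is real and has the sign of $c_0h-\widehat H(\theta,0)$.

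If $h>1$ we can take $w>0$ all along, which gives the path with $\arg\zeta=0$. If $h<1$, then $w^2<0$ exactly on the interval $I_h=\{\Xi^2<c_0(1-h)\}$. We take $w=is|w|$ on $I_h$ and $w\geq0$ elsewhere, and call this path $e_s(h)$. Over $I_h$ it is the half-circle
\[
u_1=\sqrt{1-h}\;e^{is\psi},\qquad u_2=\sqrt{1-h}\;e^{is(\pi-\psi)},\qquad0\leq\psi\leq\pi.
\]
So $e_s(h)$ is homotopic in its leaf to the path with $\arg\zeta=s\pi$, which defines $F_s$.

\medskip\noindent\textbf{Step 3: the maps $b$ and $g$.}
Let $T'$ be a small disc of the line $x=-1$ around the point $z=1$, $w>0$. We use on it the coordinate $y=H^5=c_0^{-5}z^5(1-z)e^{5\kappa\pi}$. Following the real leaves near $z=1$ from $\theta=-\pi$ to $\theta=\pi$ gives $g(y)=\lambda^{-5}y$ for $0\leq y\leq3$, provided $d$ was taken small enough.

For real $h\in[1.02,1.2]$, follow the real leaf from $T$ with $\theta$ decreasing from $\pi$. The variable $z$ increases. At $z=5/6$ the leaf turns back, and we follow it until $\theta=\pi$ again. This path does not meet $w=0$. Indeed $w^2>0$ when $z\geq5/6$, while the real points with $w=0$ and $\theta\leq\pi$ satisfy $H\leq1$. The path ends on $T'$ and defines $b(h)=h^5$.

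For $h$ near $\rho$, cut this path at its two intersections with $\theta=-\pi$. The three pieces are the paths of $F$, $b$ and $g$. Hence $b\simeq g\circ b\circ F$.

We take for $V$ a thin convex neighbourhood of $[0,3]$, and then choose $\delta$ small. We take for $\OO$ a bounded neighbourhood of all these paths and of the bidisc $|u_1|,|u_2|\leq7R/4$, with closure disjoint from $x=0$. Let $X^0$ be dual to the product of $\omega^0$ by a power of $x$ which makes it polynomial. The power will be fixed in (\ref{kick}), and has no effect on the foliation in $\OO$. By compactness, (b) and (c) hold for all $X$ near $X^0$.

\subsection{Passage of the saddle}
We now define $F$ for $X$ near $X^0$. This is the classical Dulac map, of the kind used in \cite{MM}; we need an estimate which is uniform in $X$.

The field $X$ has a singular point near $u=0$, whose ratio of eigenvalues is close to $-1$. By the invariant manifold theorem \cite[\S7]{IY}, this point has two smooth separatrices, which depend holomorphically on $X$. They extend to graphs over discs of radius $3R/2$, close to the axes. We straighten them by a change of coordinates close to the identity, and keep the notation $(u_1,u_2)$. On the bidisc of radius $5R/4$ the foliation is then given by
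\[
\frac{du_1}{u_1}=-\alpha(u)\,\frac{du_2}{u_2},
\]
where $\alpha$ is holomorphic and $\|\alpha-1\|_\infty\to0$ as $X\to X^0$. Put $\alpha_0=\alpha(0)$.

The separatrix $u_2=0$ reaches $T$ at a point $H=h_*(X)$ close to $1$. We define the coordinate on $T$ by $h=H/h_*(X)$. The holonomy from $T$ to $\{u_1=R\}$ then sends $h=1+\zeta$ to a point $u_2^{\rm in}$ such that $Ru_2^{\rm in}/\zeta$ is uniformly close to $1$.

Let $\xi=\log u_2$ run along the segment from $\log u_2^{\rm in}$ to $\log R$. Its real part increases by at least $\log(R^2/4)>3$, and its imaginary part varies by at most $5$. Hence $\Re d\xi\geq|d\xi|/2$, and for $X$ close to $X^0$,
\[
d\log|u_1|=-\Re(\alpha\,d\xi)\leq-|d\xi|/3.
\]
So the solution stays in the bidisc of radius $R$, and $\int(|u_1|+|u_2|)\,|d\xi|\leq5R$. By the Schwarz lemma, $\int(\alpha-\alpha_0)\,d\xi=O(\|\alpha-1\|_\infty)$. The path therefore reaches $\{u_2=R\}$ at the point
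\begin{equation}\label{dulac}
u_1^{\rm out}=R\,\big(u_2^{\rm in}/R\big)^{\alpha_0}\,\big(1+O(\|\alpha-1\|_\infty)\big).
\end{equation}
Composing with the holonomy from $\{u_2=R\}$ to $T$ defines $F$ on $\Sigma$. Since $\arg\zeta$ is bounded on $\Sigma$, formula (\ref{dulac}) proves (a).

It also shows that $F$ differs from its limit at $\zeta=0$ by $O(|\zeta|^{\Re\alpha_0})$. Cauchy's inequality then gives, uniformly in $X$,
\begin{equation}\label{deriv}
|\partial_\zeta F|\leq C|\zeta|^{\Re\alpha_0-1}\qquad\text{for }|\zeta|\leq1,\ |\arg\zeta|\leq5\pi/4.
\end{equation}

\subsection{Choice of the perturbation}\label{kick}
We have $\omega^0=M\,dH$ with $M=c_0(1-z)^{4/5}e^{-\kappa\theta}$. Let $B$ be a polynomial in $(\sin\theta,w)$ with real coefficients, and put
\[
\omega^\eps=\omega^0-\eps B\,d\theta.
\]
We multiply by a power of $x$, independent of $\eps$, which makes this form polynomial. The dual vector field is $X^\eps=X^0+\eps Z$. It remains to choose $B$ so that (d) and (e) hold.

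Along the leaves of $X^\eps$ we have $dH=\eps(B/M)\,d\theta$. The normalization by $h_*=1+O(\eps)$ commutes with $h\mapsto\lambda h$. So for $h\in J$,
\[
F_s(h)=\lambda h+\eps\lambda\int_{e_s(h)}\frac BM\,d\theta+O(\eps^2).
\]
The function $B/M$ is real on the real parts of $e_s(h)$. Over $I_h$ it takes conjugate values for $s=+1$ and $s=-1$. The coefficient of $\eps$ is therefore of the form $A(h)+isK(h)$, with $A$ and $K$ real on $J$. By (a) the whole expansion extends holomorphically and uniformly to $N$. Moreover
\begin{equation}\label{period}
K(h)=\frac\lambda{2i}\oint\frac BM\,d\theta,
\end{equation}
the integral being taken over the loop $e_+(h)-e_-(h)$, which is a circle of the annulus $u_1u_2=h-1$ in the chart.

Suppose for a moment that $B/M=q(H)\,w$ on $\Delta$, where $q$ is a real polynomial. Since $\theta$ decreases along $e_+(h)$, formula (\ref{period}) gives
\[
K(h)=-\lambda\,q(h)\,S(h),\qquad S(h)=\int_{I_h}|w|\,|d\theta|.
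\]
The function $S$ is analytic and positive on $J$, and $1\notin J$. By the Weierstrass theorem we can choose $q$ with $q(1)>0$ such that $-\lambda qS$ is within $10^{-7}$ of $\lambda r-2$ in $C^2(J)$.

We now take for $B$ a Taylor polynomial of high order of $M\,q(H)\,w$ in the variables $(\sin\theta,w)$. It has real coefficients, and approximates this function uniformly on the chart. The integral (\ref{period}) is holomorphic in $h$ near $J$. So by Cauchy's inequalities we get
\[
\|K(r)-(\lambda r-2)\|_{C^2(J)}\leq10^{-6},\qquad\partial_w(B/M)>0\ \text{ at }u=0.
\]
The first inequality is (d).

Finally, near the saddle $X^\eps$ is proportional to the real vector field
\[
\dot\theta=\partial_wH,\qquad\dot w=-\partial_\theta H+\eps B/M.
\]
Let $\chi_1$ and $\chi_2$ be its eigenvalues along the axes of $u_1$ and $u_2$. For $\eps=0$, on the positive half of the first axis we have $\Xi>0$ and $w>0$, hence $\dot\theta>0$. So $\chi_1>0>\chi_2$ for small real $\eps$. The sum $\chi_1+\chi_2$ is the divergence $\eps\,\partial_w(B/M)$, which is positive for small $\eps>0$. Thus $\alpha_0=-\chi_1/\chi_2>1$ for $X^\eps$, and $\Re\alpha_0\geq1+\beta>1$ on a neighbourhood of $X^\eps$. Together with (\ref{deriv}) this gives (e), and Theorem (\ref{existence}) is proved.\qed

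\section{Closing of the block}\label{s5}

We prove Proposition (\ref{closing}). Write $X=X^\eps$, and let $L'$ and $L$ be its leaves through $y_X$ and $p_X$.

\medskip\noindent\textbf{Step 1: leaving a large disc.}
Every leaf of a polynomial vector field is unbounded. Otherwise the corresponding solution would exist for all complex times, and would be constant by Liouville's theorem. The linear forms which are bounded on a given leaf thus form a proper subspace. So we can choose linear coordinates $(x_1,x_2)$ such that $x_1$ is unbounded on both $L$ and $L'$. Write $X=P_1\partial_{x_1}+P_2\partial_{x_2}$.

Choose a closed disc $D$ of the $x_1$-plane whose interior contains $x_1(\overline\OO)$, and whose boundary avoids the countably many critical values of $x_1$ on $L$ and $L'$. There is a path in $L'$ from $y_X$ to a point $q'$ over $\partial D$, and a path in $L$ from a point $q$ over $\partial D$ to $p_X$. We take them over the interior of $D$ except at $q'$ and $q$. At these two points $P_1\neq0$, so $x_1$ is a coordinate on the leaf. We may therefore assume that $x_1(q)\neq x_1(q')$, and that near $q'$ and $q$ the paths project onto radii of $D$.

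\medskip\noindent\textbf{Step 2: a connection with continuous coefficients.}
By general position there is a smooth arc from $q'$ to $q$ which avoids $\{P_1=0\}$, is tangent to the leaves at its ends, and is a graph $x_2=f(x_1)$ over a simple arc $\Gamma$ meeting $D$ only at its ends. Define a continuous function $\phi_0$ on $D\cup\Gamma$ by
\[
\phi_0=0\ \text{ on }D,\qquad\phi_0=P_1(x_1,f)\,f'-P_2(x_1,f)\ \text{ on }\Gamma.
\]
Let $\phi_1$ be another continuous function on $D\cup\Gamma$ which vanishes on $D$. Consider the fields
\[
X+\big(\phi_0(x_1)+a\phi_1(x_1)\big)\partial_{x_2}.
\]
Over $D$ they are equal to $X$. Over $\Gamma$ they define the equations $dx_2/dx_1=(P_2+\phi_0+a\phi_1)/P_1$, and $f$ is a solution for $a=0$. Following the first path, then $\Gamma$, then the second path, we send $y_X$ to a point $\kappa_0(a)\in T$. The function $\kappa_0$ is holomorphic near $0$, and $\kappa_0(0)=p_X$. By the variational equation, $\kappa_0'(0)$ is the integral over $\Gamma$ of $\phi_1$ against a continuous weight without zeros. We choose $\phi_1$ so that $\kappa_0'(0)\neq0$.

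\medskip\noindent\textbf{Step 3: approximation.}
We use Mergelyan's theorem \cite[Chapter II]{G}: if the complement of a compact set of $\C$ has finitely many components, then every function continuous on the set and holomorphic in its interior is a uniform limit of rational functions with poles off the set. We approximate $\phi_0$ and $\phi_1$ on $D\cup\Gamma$ by rational functions $\varrho_0$ and $\varrho_1$, and put
\[
X_a=X+\big(\varrho_0(x_1)+a\varrho_1(x_1)\big)\partial_{x_2}.
\]
If the approximation is good enough, $X_a\in\U'$ for $|a|\leq1$.

Near $q'$ and $q$ we lift the same radii as before, so the lifted paths remain over $D\cup\Gamma$. Solutions of differential equations depend continuously on the coefficients in the uniform norm. Hence the resulting holonomy $k^0$ of $X_a$ is such that $k^0(y_{X_a})-p_{X_a}$ is uniformly close to $\kappa_0(a)-p_X$ on a fixed small disc around $a=0$. By Rouch\'e's theorem this function has a simple zero $a_*$.

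Let $\Pi(x_1)$ be a common denominator of $\varrho_0$ and $\varrho_1$ without zeros on $D\cup\Gamma$. The polynomial fields $X_*=\Pi\,X_{a_*}$ and $Y=\Pi\varrho_1\,\partial_{x_2}$ have the required properties. This proves (\ref{closing}), and completes the proof of the main theorem.\qed

\begin{thebibliography}{99}

\bibitem{CDFG} {\sc G. Calsamiglia, B. Deroin, S. Frankel, A. Guillot}, {\it Singular sets of holonomy maps for algebraic foliations}, J. Eur. Math. Soc. {\bf 15} (2013), 1067--1099.

\bibitem{D} {\sc N. Dimitrov}, {\it Rapid evolution of complex limit cycles}, arXiv:1005.1697; {\it An example of rapid evolution of complex limit cycles}, arXiv:1106.2786.

\bibitem{G} {\sc T. W. Gamelin}, {\it Uniform algebras}, Prentice-Hall (1969).

\bibitem{H} {\sc N. Hussenot}, {\it Analytic continuation of holonomy germs of Riccati foliations along Brownian paths}, arXiv:1310.4763.

\bibitem{I1} {\sc Yu. Ilyashenko}, {\it Centennial history of Hilbert's 16th problem}, Bull. Amer. Math. Soc. {\bf 39} (2002), 301--354.

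\bibitem{I2} {\sc Yu. Ilyashenko}, {\it Persistence theorems and simultaneous uniformization}, Trudy Mat. Inst. Steklova {\bf 254} (2006), 196--214.

\bibitem{I3} {\sc Yu. Ilyashenko}, {\it Complex length and persistence of limit cycles in a neighborhood of a hyperbolic polycycle}, Publ. Mat., Extra volume (2014), 279--296.

\bibitem{IY} {\sc Yu. Ilyashenko, S. Yakovenko}, {\it Lectures on analytic differential equations}, Graduate Studies in Mathematics {\bf 86}, Amer. Math. Soc. (2008).

\bibitem{MM} {\sc D. Mar\'{\i}n, J.-F. Mattei}, {\it Incompressibilit\'e des feuilles de germes de feuilletages holomorphes singuliers}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008), 855--903.

\bibitem{PL} {\sc I. G. Petrovskii, E. M. Landis}, {\it On the number of limit cycles of the equation $dy/dx=P(x,y)/Q(x,y)$, where $P$ and $Q$ are polynomials of 2nd degree}, Mat. Sb. {\bf 37} (1955), 209--250.

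\bibitem{S} {\sc R. Schreier}, {\it On the use of chaos to reduce idle-channel tones in delta-sigma modulators}, IEEE Trans. Circuits Systems I {\bf 41} (1994), 539--547.

\bibitem{T} {\sc Tan Lei}, {\it Similarity between the Mandelbrot set and Julia sets}, Comm. Math. Phys. {\bf 134} (1990), 587--617.

\end{thebibliography}
\end{document}
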